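\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,xspace}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\wt}{\mathtt{wt}}
\newcommand{\ww}{\mathbf{w}}
\newcommand{\lev}{\mathsf{lev}}
\newcommand{\Tab}{\mathsf{Tab}}
\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\Del}{\mathsf{Del}}
\newcommand{\wmc}{\textsc{wMC}\xspace}
\newcommand{\wmct}{\textsc{wMC-Tree}\xspace}
\newcommand{\wdpc}{\textsc{wDPC}\xspace}
\newcommand{\defproblem}[3]{\medskip\noindent\fbox{\begin{minipage}{0.96\textwidth}
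#1\\ \textbf{Input:} #2\\ \textbf{Question:} #3\end{minipage}}\medskip}

\title{Weighted Multicut in Time $2^{\OO(k\log k)}\cdot n^{\OO(1)}$\\
in Trees and in General Graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In \textsc{Weighted Multicut} we are given an undirected graph with weights on its
vertices (or edges), a set of terminal pairs and an integer $k$, and we look for a
lightest set of at most $k$ vertices (or edges) that separates every pair.
Galby, Marx, Schepper, Sharma and Tale solved the problem on trees in randomized time
$2^{\OO(k^4)}\cdot n^{\OO(1)}$. Kim, Masa\v{r}\'ik, Pilipczuk, Sharma and Wahlstr\"om
then solved it on general graphs in randomized time $2^{k^{\OO(1)}}\cdot n^{\OO(1)}$.
We give a deterministic algorithm for general graphs that runs in time
$2^{\OO(k\log k)}\cdot n^{\OO(1)}$. This matches the recent bound of Chu et al.\ for
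the unweighted problem. The main tool is a short new proof of directed flow
augmentation, which lowers its cost from $2^{\OO(k^4\log k)}$ to $2^{\OO(k\log k)}$.

We also solve the problem on trees with $\ell$ leaves in time
$2^{\OO(\ell\log \ell)}\cdot n^{\OO(1)}$ for every $k$, which answers a question of
Galby et al. Both exponents are within a logarithmic factor of the lower bound given by
the Exponential Time Hypothesis. We do not close this gap.
\end{abstract}

\section{Introduction}

Let $G$ be an undirected graph and let $\PP\subseteq V(G)\times V(G)$ be a set of
terminal pairs. A set $S\subseteq V(G)$ is a \emph{multicut} if no component of $G-S$
contains both vertices of a pair. Marx and Razgon~\cite{MR} and Bousquet et
al.~\cite{BDT} proved that finding a multicut of size at most $k$ is fixed-parameter
tractable (FPT) in $k$. Chu et al.~\cite{Chu} recently reduced the running time to
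$2^{\OO(k\log k)}\cdot n^{\OO(1)}$; see also~\cite{ALLS}. These algorithms push a
solution towards an important separator. Pushing can make a solution heavier, so they
do not apply when the vertices have weights.

\paragraph*{Weighted Multicut.}
We study the following problem, and write \wmct for its restriction to trees.

\defproblem{\textsc{Weighted Multicut} (\wmc)}
{An undirected graph $G$, terminal pairs $\PP$, weights $\wt:V(G)\to\mathbb{N}$, and
integers $\ww$ and $k$.}
{Is there a multicut $S$ with $|S|\le k$ and $\wt(S)\le\ww$?}

Terminals may be deleted, and a vertex is protected from deletion by giving it weight
$\ww+1$. The edge deletion version is a special case: subdivide each edge, move its
weight to the new vertex, and protect the old vertices.

Bousquet et al.~\cite{BDTY} asked whether the weighted problem is FPT on trees. Galby
et al.~\cite{GMSST} showed that it is, with a randomized algorithm running in time
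$2^{\OO(k^4)}\cdot n^{\OO(1)}$. Kim et al.~\cite{KMPSW} extended fixed-parameter
tractability to all graphs. Their running time is $2^{k^{\OO(1)}}\cdot n^{\OO(1)}$ with
an exponent of unspecified degree, and their first branching phase alone takes time
$2^{\OO(k^4\log k)}\cdot n^{\OO(1)}$.

\paragraph*{Main Result.}
We improve both results, and reach the bound that was so far known only without
weights.

\begin{theorem}\label{thm:main}
\wmc, and in particular \wmct, can be solved deterministically in time
$2^{\OO(k\log k)}\cdot n^{\OO(1)}$.
\end{theorem}

\paragraph*{Flow Augmentation.}
The two earlier weighted algorithms rest on the directed flow augmentation of Kim,
Kratsch, Pilipczuk and Wahlstr\"om~\cite{FA1}. This technique adds undeletable arcs to a
digraph so that an unknown minimal $(s,t)$-cut of size at most $k$ becomes a minimum
cut. It succeeds with probability $2^{-\OO(k^4\log k)}$ and can be derandomized. For
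edge cuts in undirected graphs the probability is $2^{-\OO(k\log k)}$~\cite{FA2}, but
the directed bound has not been improved since (see~\cite{ASW}).

We prove a faster version directly for the pair cuts of Kratsch and
Wahlstr\"om~\cite{KW}. Let $D$ be a digraph whose arcs are \emph{deletable} (capacity
$1$) or \emph{undeletable} (capacity $\infty$). Let $s\in V(D)$ and
$\CC\subseteq V(D)\times V(D)$. For a set $S$ of deletable arcs, $R(S)$ is the set of
vertices reachable from $s$ in $D-S$. We call $S$ a \emph{pair cut} if $R(S)$ does not
contain both vertices of any pair of $\CC$. \textsc{Weighted Digraph Pair Cut} (\wdpc)
asks for a lightest pair cut of size at most $k$.

\begin{theorem}\label{thm:aug}
Given $(D,s,\CC)$ and $k\ge1$, add a new isolated vertex $t$ to $D$. In deterministic
time $(k\log n)^{\OO(k)}\cdot n^{\OO(1)}$ one can list $(k\log n)^{\OO(k)}$ sets of new
undeletable arcs with the following property. For every inclusion-minimal pair cut $S$
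with $|S|\le k$, the list has a set $A$ such that no arc of $A$ leaves $R(S)$ and the
maximum $(s,t)$-flow in $D+A$ has value $|S|$.
\end{theorem}

Here $(k\log n)^{\OO(k)}\le 2^{\OO(k\log k)}\cdot n^{\OO(1)}$. Taking
$\CC=\{(t_0,t_0)\}$ and identifying $t$ with $t_0$ gives flow augmentation for minimal
$(s,t_0)$-cuts. The list in~\cite{FA1} has size
$2^{\OO(k^4\log k)}(\log n)^{\OO(k^3)}$ in this case. We also solve \wdpc, the
subroutine used by Galby et al., in time $2^{\OO(k\log k)}\cdot n^{\OO(1)}$
(Corollary~\ref{cor:dpc}).

\paragraph*{Structural Parameterizations.}
Galby et al.~\cite{GMSST} solve the problem without a size bound in time
$2^{\OO(\ell^2\log\ell)}\cdot n^{\OO(1)}$ on trees with $\ell$ leaves. They ask whether
the problem with both bounds is FPT in $\ell$. The next theorem answers this question
and, with $k=n$, improves their running time.

\begin{theorem}\label{thm:leaves}
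For every $k$, \wmct can be solved deterministically in time
$2^{\OO(\ell\log\ell)}\cdot n^{\OO(1)}$, where $\ell$ is the number of leaves.
\end{theorem}

\paragraph*{Our Methods.}
The proof has three parts. The first is Theorem~\ref{thm:aug}. As in~\cite{FA1}, we look
at the last vertex of a flow path that is residually reachable from a given vertex, and
we join many residual paths into one augmenting path by undeletable arcs. The new
ingredient is a set of vertex sequences, called \emph{probes}, which is kept when the
flow changes. In each step we either increase the flow or add a probe that leads, inside
$R(S)$, to a further arc of $S$. Each kind of step occurs at most $k$ times and has only
$(k\log n)^{\OO(1)}$ options.

After augmentation, it remains to choose one arc on each of $k$ paths, subject to
clauses such as $(x_i\le a)\vee(x_j\ge b)$. This task was known to be
FPT~\cite{FA1,FA3}. In the second part we solve it in time
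$2^{\OO(k\log k)}\cdot n^{\OO(1)}$ by adapting two results on twin-width: the
contraction of chains by Balab\'an and Hlin\v{e}n\'y~\cite{BH}, and the dynamic program
over connected sets by Bonnet et al.~\cite{TW3}. Twin-width was first combined with
flow augmentation by Hatzel et al.~\cite{Hat}; see~\cite{JLVW} for related constraint
problems.

The third part starts, as in~\cite{MR,KMPSW}, with iterative compression, which leaves
at most $k+1$ relevant components. We treat the boundary of each one as a pair cut.
These boundaries overlap, and their total size can be quadratic in $k$. However, a
vertex that lies on three of them is determined uniquely and can be removed. This
argument replaces the reduction to bipedal instances in~\cite{MR,KMPSW,Chu}.

\paragraph*{Organization.}
Section~\ref{sec:prelim} fixes the notation. Section~\ref{sec:aug} proves
Theorem~\ref{thm:aug}, and Section~\ref{sec:csp} solves the resulting constraint
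problem. Theorems~\ref{thm:main} and~\ref{thm:leaves} are proved in
Sections~\ref{sec:main} and~\ref{sec:leaves}. Section~\ref{sec:future} discusses the
remaining gap.

\section{Notation and Preliminaries}\label{sec:prelim}

We write $[n]=\{1,\dots,n\}$. In running times, $n\ge4$ is the length of the input, with
weights in binary. Logarithms are to base $2$. Since $y^j\le j!\,e^y$ for $y\ge0$, we
have $(\log n)^j\le j!\,n^2$. Hence
\begin{equation}\label{eq:log}
(k\log n)^{\OO(k)}\le 2^{\OO(k\log k)}\cdot n^{\OO(1)}.
\end{equation}

\paragraph*{Flows.}
A \emph{flow} of value $\lambda$ is a list $P_1,\dots,P_\lambda$ of simple
$(s,t)$-paths in which no deletable arc is used twice. Its \emph{residual graph} is
obtained by removing the used deletable arcs and adding the reverse of every used arc.
If the residual graph has an $(s,t)$-path, then there is a flow of larger value. A
vertex set is \emph{closed} if no residual arc leaves it. The following is immediate
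from the definition.

\begin{observation}\label{obs:closed}
A closed set $Z$ meets each $P_i$ in an initial subpath, and every arc leaving $Z$ is a
deletable arc of some $P_i$. Thus, if $s\in Z$ and no $P_i$ lies entirely in $Z$, then
exactly $\lambda$ arcs leave $Z$, one on each path.
\end{observation}

\paragraph*{Threshold Formulas.}
Consider variables with finite linearly ordered domains. A \emph{literal} is a condition
$x\in I$, where $I$ is an initial or a final segment of the domain of $x$. A
\emph{clause} is a disjunction of two literals, and a \emph{threshold formula} is a
conjunction of clauses. The negation of a literal is again a literal.

\paragraph*{Hashing.}
We use a standard construction.

\begin{lemma}\label{lem:hash}
In time polynomial in $n$ and $k$ one can compute a family $\FF$ of $(k\log n)^{\OO(1)}$
subsets of $[n]$ with the following property. For all $i\in[n]$ and
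$J\subseteq[n]\setminus\{i\}$ with $|J|\le2k$, some $F\in\FF$ contains $i$ and is
disjoint from $J$.
\end{lemma}
\begin{proof}
Take all residue classes modulo each of the first $\lceil2k\log n\rceil+1$ primes. The
product $\prod_{j\in J}|i-j|\le n^{2k}$ has at most $2k\log n$ prime divisors, so one of
our primes does not divide it. The class of $i$ modulo that prime avoids $J$.
\end{proof}

\section{Flow Augmentation for Pair Cuts}\label{sec:aug}

In this section we prove Theorem~\ref{thm:aug} with a branching algorithm, and then
restate it in terms of threshold formulas. Let $\FF$ be the family of
Lemma~\ref{lem:hash}.

A \emph{probe} is a sequence of distinct vertices. A \emph{state} consists of a set $A$
of added undeletable arcs and a set $\HH$ of probes. We discard a state if $D+A$ has a
flow of value greater than $k$. Otherwise we fix a maximum flow $P_1,\dots,P_\lambda$ of
$D+A$ and denote its residual graph by $D^*$.

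Let $H=(h_1,h_2,\dots)$ be a probe. The \emph{level} $\lev_H(v)$ of a vertex $v$ is the
least $a$ such that $v$ is reachable from $h_a$ in $D^*$, or $\infty$ if there is no
such $a$. Levels do not decrease along a path $P_i$, because $D^*$ contains the reverse
of $P_i$. For each finite level that occurs on $P_i$, the last vertex of $P_i$ with this
level is a \emph{milestone} of $(H,P_i)$. We list the milestones in their order on
$P_i$.

Let $v_1,\dots,v_r$ be vertices with finite levels $a_1<\dots<a_r$, where $r\ge1$. To
\emph{link} them along $H$ means to add to $A$ the arcs
\[
(s,h_{a_1}),\quad (v_1,h_{a_2}),\quad\dots,\quad(v_{r-1},h_{a_r}),\quad(v_r,t).
\]

\paragraph*{Branching Algorithm.}
We start with $A=\emptyset$ and $\HH=\{(s)\}$, branch to depth $2k$, and output the set
$A$ of every state that is not discarded. A state has the following children, where
choices that give an empty sequence are skipped.

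\begin{enumerate}[(B1)]
\item Choose $H,H'\in\HH$ and $F\in\FF$. Consider the points
$(\lev_H(p),\lev_{H'}(q))$ for $(p,q)\in\CC$ that have both coordinates finite. For each
coordinatewise minimal point, keep one pair that attains it. Number the kept pairs
$(p_1,q_1),\dots,(p_r,q_r)$ so that $\lev_H(p_j)$ strictly increases with $j$; then
$\lev_{H'}(q_j)$ strictly decreases. In one child, link the vertices $p_j$ with $j\in F$
along $H$. In another, link the vertices $q_j$ with $j\in F$, in reverse order, along
$H'$.
\item Choose $H\in\HH$ and $i\in[\lambda]$. Link all milestones of $(H,P_i)$ along $H$.
\item Choose $H\in\HH$, $i\in[\lambda]$ and $F\in\FF$. Let $v_1,\dots,v_r$ be the
milestones of $(H,P_i)$. For $j<r$, let $Q_j$ be the subpath of $P_i$ that starts at
$v_j$ and ends just before $v_{j+1}$. Let $Q_r$ be the subpath from $v_r$ to $t$. Add to
$\HH$ the concatenation of the $Q_j$ with $j\in F$, in increasing order of $j$.
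\end{enumerate}

For the analysis, fix a minimal pair cut $S$ with $|S|\le k$ and put $R=R(S)$. The arcs
of $D$ that leave $R$ belong to $S$ and form a pair cut. By minimality they are exactly
the arcs of $S$. A state is \emph{safe} if no arc of $A$ leaves $R$. In a safe state $S$
separates $s$ from $t$, so $\lambda\le|S|$ and the state is not discarded.

For a probe $H$, let $\rho(H)$ be the largest $a\ge0$ with $h_1,\dots,h_a\in R$. A level
$a\le\rho(H)$ is \emph{bad} for $H$ if some vertex $v\notin R$ has $\lev_H(v)=a$.

\begin{lemma}\label{lem:bad}
In a safe state, at most $|S|-\lambda$ arcs of $D^*$ leave $R$. Consequently, every
probe has at most $k$ bad levels.
\end{lemma}
\begin{proof}
Suppose that the flow uses $e$ arcs of $S$. Each flow path leaves $R$ once more often
than it enters $R$, so the paths enter $R$ exactly $e-\lambda$ times in total. A
residual arc leaving $R$ is an unused arc of $S$ or the reverse of a used arc entering
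$R$. There are at most $(|S|-e)+(e-\lambda)$ such arcs.

Let $a$ be a bad level for $H$. Take a path in $D^*$ from $h_a\in R$ to a vertex
$v\notin R$ of level $a$. Every vertex of this path has level exactly $a$, since a
smaller level would be inherited by $v$. So some residual arc leaving $R$ has both ends
at level $a$. Different bad levels give different arcs.
\end{proof}

\begin{lemma}\label{lem:link}
In a safe state, link $v_1,\dots,v_r$ along $H$. Suppose that for some $g\in[r]$ we have
$\lev_H(v_g)\le\rho(H)$ and $v_g,\dots,v_r\notin R$. Then the new state is safe and has
a larger maximum flow.
\end{lemma}
\begin{proof}
The first $g$ new arcs have the heads $h_{a_1},\dots,h_{a_g}$, which lie in $R$. The
others have the tails $v_g,\dots,v_r$, which lie outside $R$. Hence no new arc leaves
$R$. The new arcs and the residual paths from $h_{a_j}$ to $v_j$ form an $(s,t)$-walk in
the residual graph of the old flow.
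\end{proof}

An arc of $S$ is \emph{found} if its tail is one of $h_1,\dots,h_{\rho(H)}$ for some
$H\in\HH$. The \emph{measure} of a safe state is $\lambda$ plus the number of found
arcs, so it is at most $2k$. Whether an arc is found does not depend on $A$ or on the
flow. In particular, a found arc stays found.

\begin{lemma}\label{lem:progress}
Every safe state with $\lambda<|S|$ has a safe child of larger measure.
\end{lemma}
\begin{proof}
Let
\[
Z=\{v : \lev_H(v)\le\rho(H)\text{ for some }H\in\HH\}.
\]
This set is closed. It contains $s$ and the tail of every found arc.

\medskip\noindent
\textbf{Case 1.} \emph{$Z$ contains both vertices of a pair of $\CC$.}
Then there are $H,H'\in\HH$ and an index $g$ in the list of (B1) with
$\lev_H(p_g)\le\rho(H)$ and $\lev_{H'}(q_g)\le\rho(H')$. Since $S$ is a pair cut, $p_g$
or $q_g$ lies outside $R$. Assume that $p_g\notin R$; the other case is symmetric, with
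the list reversed.

Let $J=\{j>g: p_j\in R\}$. For $j\in J$ we have $q_j\notin R$ and
$\lev_{H'}(q_j)<\rho(H')$, so $\lev_{H'}(q_j)$ is bad for $H'$. These levels are
distinct, and Lemma~\ref{lem:bad} gives $|J|\le k$. Choose $F\in\FF$ that contains $g$
and avoids $J$. Then $p_j\notin R$ for all $j\in F$ with $j\ge g$. By
Lemma~\ref{lem:link}, the corresponding child in (B1) is as required.

\medskip\noindent
\textbf{Case 2.} \emph{Some vertex $v\in Z$ lies on a path $P_i$ strictly after the last
vertex of $P_i$ in $R$.}
Choose $H\in\HH$ with $\lev_H(v)\le\rho(H)$. The milestone of $(H,P_i)$ with level
$\lev_H(v)$ is $v$ or comes after $v$. So this milestone and all later ones lie outside
$R$. By Lemma~\ref{lem:link}, the corresponding child in (B2) is as required.

\medskip\noindent
\textbf{Case 3.} \emph{Neither of the above holds.}
As Case~2 fails, no $P_i$ lies entirely in $Z$. By Observation~\ref{obs:closed}, the set
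$C$ of arcs leaving $Z$ consists of one deletable arc from each $P_i$. We have
$R(C)\subseteq Z$, and Case~1 fails, so $C$ is a pair cut.

We claim that $R\not\subseteq Z$. Otherwise, since Case~2 fails, the last vertex of each
$P_i$ in $Z$ is also its last vertex in $R$. Then $C\subseteq S$ and $|C|=\lambda<|S|$,
which contradicts the minimality of $S$.

Take a path in $D[R]$ from $s$ to a vertex of $R\setminus Z$. It leaves $Z$ through an
arc $(y,y')\in C$ with $y,y'\in R$. This arc lies on some $P_i$. Follow $P_i$ from $y$
up to the first arc $(w,w')$ that leaves $R$. This arc belongs to $S$. It is not found,
because $w$ comes after $y$ on $P_i$ and hence $w\notin Z$.

Choose $H\in\HH$ with $\lev_H(y)\le\rho(H)$. Since $y'\notin Z$, we have
$\lev_H(y')>\rho(H)$, so $y$ is a milestone of $(H,P_i)$. In the notation of (B3), let
$y=v_g$ and let $w$ lie on $Q_f$, where $f\ge g$. The part of $P_i$ from $y$ to $w$ lies
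in $R$. It contains $Q_g,\dots,Q_{f-1}$ and the part of $Q_f$ up to $w$.

Let $J$ be the set of indices $j<g$ for which $Q_j$ is not contained in $R$. For
$j\in J$, either $v_j\notin R$, in which case $\lev_H(v_j)$ is bad for $H$, or $Q_j$
contains an arc of $S$. Each of the two possibilities accounts for at most $k$ indices.
So $|J|\le2k$, and some $F\in\FF$ contains $f$ and avoids $J$. The probe that (B3)
creates for $H$, $i$ and $F$ lies in $R$ up to and including $w$. Thus $(w,w')$ is found
in this child. The child is safe and has the same flow value, since $A$ is unchanged.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aug}]
The initial state is safe. By Lemma~\ref{lem:progress}, we reach a safe state with
$\lambda=|S|$ in at most $2k$ steps, and its set $A$ is in the output. Every state has
at most $2k+1$ probes. It therefore has $(k\log n)^{\OO(1)}$ children, each computable
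in polynomial time. So the branching tree has $(k\log n)^{\OO(k)}$ nodes.
\end{proof}

We use the theorem in the following form.

\begin{definition}
A \emph{layout} for $(D,s,\CC)$ consists of sequences $L_1,\dots,L_m$ of distinct
deletable arcs, called \emph{lines}, and a threshold formula with one variable $x_i$ of
domain $L_i$ for each line. We require that $\{x_1,\dots,x_m\}$ is a pair cut for every
satisfying assignment.

The layout \emph{displays} a pair cut $S$ if $m=|S|$ and some satisfying assignment has
the following two properties: $\{x_1,\dots,x_m\}=S$, and for each $i$, every arc that
precedes $x_i$ on $L_i$ has both ends in $R(S)$.
\end{definition}

\begin{corollary}\label{cor:layout}
For $k\ge1$, one can list in time $(k\log n)^{\OO(k)}\cdot n^{\OO(1)}$ a family of
$(k\log n)^{\OO(k)}$ layouts, each with at most $k$ lines, such that every minimal pair
cut of size at most $k$ is displayed by one of them. For $k=0$, at most one layout is
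needed.
\end{corollary}
\begin{proof}
If $\emptyset$ is a pair cut, output the layout without lines. This also settles the
case $k=0$. Now take each set $A$ from Theorem~\ref{thm:aug} for which $D+A$ has a
maximum flow $P_1,\dots,P_\lambda$ with $1\le\lambda\le k$. Let $L_i$ list the deletable
arcs of $P_i$ in order. For a vertex $v$, let $\xi_{i,v}$ be the condition that $v$ is
reachable in $D^*$ from the tail of $x_i$. It holds on a final segment of $L_i$, so it
is a literal. For all $i,j\in[\lambda]$ we take the clauses
\begin{align*}
&\neg\xi_{i,p}\vee\neg\xi_{j,q} &&\text{for each }(p,q)\in\CC,\\
&\neg\xi_{i,v}\vee(x_j>e) &&\text{for each arc $e$ of $L_j$, where $v$ is the head of $e$}.
\end{align*}
For an assignment $x$, let $Z(x)$ be the set of vertices reachable in $D^*$ from the
tails of $x_1,\dots,x_\lambda$. This set is closed and contains $s$.

Suppose that $x$ satisfies the formula. Then $Z(x)$ contains no pair of $\CC$, and it
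contains the tail but not the head of each $x_j$. By Observation~\ref{obs:closed}, the
arcs leaving $Z(x)$ are exactly $x_1,\dots,x_\lambda$. They form a pair cut, so we have
a layout.

Let $S\neq\emptyset$ be a minimal pair cut of size at most $k$, and let $A$ be the set
that Theorem~\ref{thm:aug} provides for it. By Lemma~\ref{lem:bad}, $R(S)$ is closed. So
each $P_i$ stays in $R(S)$ up to an arc $x_i\in S$ and never returns, and these
$\lambda=|S|$ arcs make up $S$. Since $Z(x)\subseteq R(S)$, all clauses are satisfied.
Thus the layout displays $S$.
\end{proof}

\section{Threshold Formulas Parameterized by the Number of Variables}\label{sec:csp}

In this section we find a lightest satisfying assignment of a threshold formula. For use
in Section~\ref{sec:leaves}, we give each value a size as well as a weight.

\begin{lemma}\label{lem:csp}
Let $\Phi$ be a threshold formula with $m$ variables, in which every value of every
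variable has a size and a weight in $\mathbb{N}$. Let $K\in\mathbb{N}$. In time
$2^{\OO(m\log m)}\cdot(n+K)^{\OO(1)}$ one can find a satisfying assignment of minimum
total weight among those of total size at most $K$, or report that there is none.
\end{lemma}

We first remove the clauses that involve only one variable, by deleting the values that
violate them. If a domain becomes empty, we stop. We group the other clauses by their
two variables, and by whether each of the two literals is an initial or a final segment.
The conjunction of a group is a $0/1$ matrix indexed by the two domains, which we call a
\emph{staircase}. After reversing one or both orders if necessary, its entries are
non-increasing along rows and columns. Each variable occurs in at most $4m$ staircases.

Suppose that every domain is partitioned into intervals, called \emph{blocks}. Two
blocks $B,B'$ of different variables are \emph{mixed} in a staircase $M$ on these
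variables if $M$ is not constant on $B\times B'$. Two blocks are \emph{adjacent} if they
are mixed in some staircase.

\begin{lemma}\label{lem:merge}
In polynomial time one can compute a sequence of partitions that starts with singletons,
merges two consecutive blocks of one variable in each step, and ends with one block per
variable, such that each block is always adjacent to at most $24m$ blocks.
\end{lemma}
\begin{proof}
We need two facts about a staircase $M$, oriented so that it is non-increasing.

(a) If the rows form $\alpha$ blocks and the columns form $\beta$ blocks, then at most
$\alpha+\beta$ pairs of blocks are mixed. Indeed, if one mixed pair came before another
in both coordinates, then a $0$ of the first would precede a $1$ of the second. So each
diagonal of the $\alpha\times\beta$ grid has at most one mixed pair.

(b) For a block $B$, let $d_M(B)$ be the number of blocks mixed with $B$ in $M$, or $1$
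if there are none. Merging two consecutive blocks of the other variable does not
increase $d_M(B)$. To see this, let $B$ be a block of columns and restrict $M$ to $B$.
The all-one rows come first, then the non-constant rows, and then the all-zero rows. If
there is a non-constant row, the blocks mixed with $B$ are exactly those that contain
such a row, and merging cannot increase their number. If there is none, at most one
block is mixed with $B$, in any partition.

The \emph{load} of $B$ is the sum of $d_M(B)$ over the staircases of its variable. It
bounds the number of blocks adjacent to $B$, and it is initially at most $4m$. In each
step, take a variable with the largest number $\beta\ge2$ of blocks. Pair up its blocks
consecutively to obtain $\lfloor\beta/2\rfloor\ge\beta/3$ disjoint candidates for the
new block. By (a), for each staircase $M$ of this variable, the sum of $d_M$ over the
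candidates is at most $\lfloor\beta/2\rfloor+\lceil\beta/2\rceil+\beta=2\beta$. Hence
some candidate has load at most $4m\cdot2\beta/(\beta/3)=24m$, and we perform this
merge. By (b), no other load increases.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:csp}]
We do dynamic programming along the sequence of Lemma~\ref{lem:merge}. Consider one of
its partitions, and let $W$ be a set of blocks of distinct variables. For $0\le j\le K$,
let $\Tab[W,j]$ be the minimum weight of an assignment that picks one value from each
block of $W$, has total size $j$, and satisfies all clauses among the variables of $W$.
It is $\infty$ if there is no such assignment.

We store these entries only when $W$ is connected under adjacency. A connected set of at
most $m$ blocks is the vertex set of a walk of length at most $2m$. So there are at most
$n(24m+1)^{2m}$ such sets, and we can enumerate them by enumerating the walks.

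The entries of an arbitrary set $W$ follow from those of its connected components. Every
staircase is constant on any two blocks from different components. If one of these
constants is $0$, all entries of $W$ are $\infty$. Otherwise the components do not
constrain each other. Then $\Tab[W,\cdot]$ is the $(\min,+)$-convolution of their
tables, which takes polynomial time to compute.

In the first partition no blocks are adjacent, so the stored entries are trivial.
Suppose that a step merges $B_1$ and $B_2$ into $B$, and let $W$ be connected in the new
partition. If $B\notin W$, then $W$ was connected before and keeps its entries. If
$B\in W$, then
\[
\Tab[W,j]=\min_{i\in\{1,2\}}\Tab\bigl[(W\setminus\{B\})\cup\{B_i\},\,j\bigr],
\]
and we evaluate the right-hand side in the previous partition as described above. At the
end we evaluate the set of all $m$ domains, minimize over $j\le K$, and recover an
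assignment by backtracking.
\end{proof}

\begin{corollary}\label{cor:dpc}
\wdpc can be solved deterministically in time $2^{\OO(k\log k)}\cdot n^{\OO(1)}$.
\end{corollary}
\begin{proof}
Weights are non-negative, so some optimal pair cut is inclusion-minimal. Apply
Lemma~\ref{lem:csp}, with all sizes $0$, to each layout of Corollary~\ref{cor:layout},
and return the lightest pair cut obtained. The time bound follows from~\eqref{eq:log}.
\end{proof}

\section{\wmc Parameterized by the Solution Size}\label{sec:main}

In this section we prove Theorem~\ref{thm:main}. We first assume that a multicut $X$
with $|X|\le k+1$ is given, and we compute a lightest multicut of size at most $k$.

For $Y,X'\subseteq V(G)$ we define a pair cut instance $D(Y,X')$ by splitting vertices.
Each $v\in V(G)\setminus Y$ gives a deletable arc $(v^-,v^+)$, which we identify with
$v$. Each edge $uv$ of $G-Y$ gives undeletable arcs $(u^+,v^-)$ and $(v^+,u^-)$. The
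source $s$ has an undeletable arc to $x^-$ for each $x\in X'\setminus Y$. The pairs are
$(p^+,q^+)$ for all $(p,q)\in\PP$ with $p,q\notin Y$. For every
$W\subseteq V(G)\setminus Y$ we have
\begin{equation}\label{eq:reach}
v^+\in R(W)\iff v\text{ lies in a component of }G-(Y\cup W)\text{ that meets }X'.
\end{equation}
A line of a layout for $D(Y,X')$ is thus a sequence of vertices of $G$.

The algorithm will put \emph{labels} on lines. Lines with the same label are meant to
select the same vertex. For a label $\alpha$ that occurs on one, two or three lines, let
$U_\alpha$ be the set of vertices $v$ such that
\begin{itemize}
\item $v$ lies on every line with label $\alpha$, and
\item no vertex precedes $v$ on two of these lines.
\end{itemize}

\begin{lemma}\label{lem:label}
If $\alpha$ occurs on two lines, then they order $U_\alpha$ in opposite ways. If
$\alpha$ occurs on three lines, then $|U_\alpha|\le1$.
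\end{lemma}
\begin{proof}
By definition, two distinct vertices of $U_\alpha$ cannot appear in the same order on
two of the lines. Among three lines, some two would order them in the same way.
\end{proof}

\paragraph*{Branching Algorithm.}
We try all possibilities for the following guesses.

\begin{enumerate}
\item Guess a set $Y_0\subseteq X$, a partition $X_1,\dots,X_m$ of $X\setminus Y_0$, and
an integer $r$ with $0\le r\le k-|Y_0|$. The labels are $1,\dots,r$. Set $Y=Y_0$.
\item For $i=1,\dots,m$, perform the following \emph{round}. Let $Y_i$ be the current
set $Y$.
\begin{enumerate}[(a)]
\item Guess an integer $k_i$ with $0\le k_i\le k$. Apply Corollary~\ref{cor:layout} to
$D(Y_i,X_i)$ with bound $k_i$, and guess a layout with exactly $k_i$ lines from the list.
\item Guess distinct labels for these lines, using only labels that so far occur on at
most two lines.
\item For each label $\alpha$ that now occurs on three lines, abandon the branch if
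$U_\alpha=\emptyset$, and otherwise add the unique vertex of $U_\alpha$ to $Y$.
\end{enumerate}
\item Abandon the branch if some label is unused or some $U_\alpha$ is empty. For each
label $\alpha$, create a variable $y_\alpha$ with domain $U_\alpha$, ordered as on the
first line with this label. In the formulas of the $m$ layouts, replace the variable of
each line by the variable of its label. Let $\Phi$ be the conjunction of the resulting
formulas.
\item Using Lemma~\ref{lem:csp}, find a satisfying assignment of $\Phi$ that minimizes
$\sum_\alpha\wt(y_\alpha)$. If there is one, output $Y_0\cup\{y_1,\dots,y_r\}$.
\end{enumerate}

Step~4 is valid because $\Phi$ is a threshold formula. Indeed, by
Lemma~\ref{lem:label}, an initial or final segment of a line with label $\alpha$ meets
$U_\alpha$ in an initial or final segment of $U_\alpha$.

\begin{lemma}\label{lem:sound}
Every output is a multicut of size at most $k$.
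\end{lemma}
\begin{proof}
Let $S'$ be an output. Then $|S'|\le|Y_0|+r\le k$. Also $Y_i\subseteq S'$ for all $i$,
since each vertex added to $Y$ is the only value of some variable.

Suppose that a component $C$ of $G-S'$ contains a terminal pair $(p,q)$. As $X$ is a
multicut, $C$ meets $X$, and hence it meets some $X_i$. Let $W\subseteq S'$ be the set
of vertices selected on the lines of round $i$. This selection satisfies the formula of
the $i$th layout, so $W$ is a pair cut of $D(Y_i,X_i)$. But $C$ avoids $Y_i\cup W$, so
$p^+,q^+\in R(W)$ by~\eqref{eq:reach}. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:complete}
Let $S$ be an inclusion-minimal multicut with $|S|\le k$. Then some output has weight at
most $\wt(S)$.
\end{lemma}
\begin{proof}
Let $C_1,\dots,C_m$ be the components of $G-S$ that meet $X$. Guess $Y_0=S\cap X$,
$X_i=C_i\cap X$ and $r=|S\setminus Y_0|$, and write
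$S\setminus Y_0=\{z_1,\dots,z_r\}$. For $v\in S$, let $C(v)$ be the component of
$G-(S\setminus\{v\})$ that contains $v$. It consists of $v$ and the components of $G-S$
adjacent to $v$. By the minimality of $S$, it contains a terminal pair.

We describe the remaining guesses so that two invariants hold. First, $Y$ consists of
$Y_0$ and the vertices $z_\alpha$ whose label $\alpha$ occurs on three lines. Second, if
a line of round $i$ has label $\alpha$, then it contains $z_\alpha$, and all vertices
that precede $z_\alpha$ on it belong to $C_i$.

Consider round $i$ and put $S_i=N(C_i)\setminus Y_i$. We have $Y_i\cup S_i\subseteq S$,
and $C_i$ is a component of $G-(Y_i\cup S_i)$ that contains $X_i$. By~\eqref{eq:reach},
\[
v^+\in R(S_i)\iff v\in C_i.
\]
So $S_i$ is a pair cut of $D(Y_i,X_i)$. It is also minimal. Indeed, for $v\in S_i$ the
connected set $C(v)$ contains $X_i$ and a terminal pair, and it avoids
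$Y_i\cup(S_i\setminus\{v\})$. By~\eqref{eq:reach}, $S_i\setminus\{v\}$ is not a pair
cut.

Guess $k_i=|S_i|$ and a layout that displays $S_i$, and fix an assignment that witnesses
this. Give the label $\alpha$ to the line on which this assignment selects $z_\alpha$.
This is allowed, because $z_\alpha\notin Y_i$ means that $\alpha$ has been used at most
twice. The second invariant holds for the new lines by the definition of displaying.
Lines with the same label come from different rounds, and the sets $C_j$ are disjoint.
So no vertex precedes $z_\alpha$ on two lines with label $\alpha$, and thus
$z_\alpha\in U_\alpha$. In particular, step~(c) does not abandon the branch, and it
preserves the first invariant.

It remains to check that every label $\alpha$ is used. The set $C(z_\alpha)$ contains a
terminal pair, so it meets $X$. Since $z_\alpha\notin X$, it contains some $C_i$, and
therefore $z_\alpha\in N(C_i)$. Either $z_\alpha\in Y_i$ and $\alpha$ was used before
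round $i$, or $z_\alpha\in S_i$ and it is used in round $i$.

The branch therefore reaches Step~4, and the assignment $y_\alpha=z_\alpha$ satisfies
$\Phi$. The output has weight at most $\wt(Y_0)+\sum_\alpha\wt(z_\alpha)=\wt(S)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Weights are non-negative, so if there is a multicut of size at most $k$, then some
lightest one is inclusion-minimal. By Lemmas~\ref{lem:sound} and~\ref{lem:complete}, the
lightest output is optimal, and there is no output if no such multicut exists.

Each label occurs on at most three lines, so $\sum_ik_i\le3k$ in every branch. As
$m\le k+1$, there are $2^{\OO(k\log k)}$ choices for Step~1, for the numbers $k_i$ and
for the labels. Round $i$ has $(k\log n)^{\OO(k_i)}$ choices of a layout. The number of
branches is therefore $(k\log n)^{\OO(k)}$. Each of them makes at most $k+1$ calls to
Corollary~\ref{cor:layout} and one call to Lemma~\ref{lem:csp} with at most $k$
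variables. By~\eqref{eq:log}, the total time is $2^{\OO(k\log k)}\cdot n^{\OO(1)}$.

We obtain $X$ by iterative compression~\cite{RSV}. Order the vertices as
$v_1,v_2,\dots$, and let $G_j$ be the subgraph induced by the first $j$ of them, with
the terminal pairs that it contains. Adding $v_j$ to a multicut of $G_{j-1}$ of size at
most $k$ gives a valid set $X$ for $G_j$. So we can run the algorithm on
$G_1,G_2,\dots$ in turn. If some $G_j$ has no multicut of size at most $k$, then neither
has $G$. Otherwise the last run returns an optimal multicut of $G$, and we compare its
weight with $\ww$.
\end{proof}

\section{\wmct Parameterized by the Number of Leaves}\label{sec:leaves}

In this section we prove Theorem~\ref{thm:leaves}. A solution may now be much larger
than $\ell$, but at most $\ell$ of its vertices have no proper ancestor in the solution.
Following Galby et al.~\cite{GMSST}, we charge the rest of the solution to these
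vertices.

Assume that $k\le n$, and root the tree $T$ arbitrarily. Let $T_u$ be the subtree rooted
at $u$, equipped with the terminal pairs that have both vertices in $T_u$. For
$0\le j\le k$, let $\Opt[u,j]$ be the minimum weight of a multicut of $T_u$ of size at
most $j$. Let $\Del[u,j]$ be the same minimum over the multicuts that contain $u$. An
entry is $\infty$ if there is no such multicut.

Let $D_u$ be the pair cut instance obtained by directing $T_u$ away from the source $u$.
All its arcs are deletable, and we identify each arc with its head. A set $W$ is then a
pair cut if and only if every terminal pair of $T_u$ has a vertex in $T_z$ for some
$z\in W$.

\begin{lemma}\label{lem:tree}
$\Opt[u,j]$ is the minimum of $\Del[u,j]$ and of the sums $\sum_{z\in W}\Del[z,j_z]$,
taken over all pair cuts $W$ of $D_u$ and all positive integers $j_z$ with
$\sum_{z\in W}j_z\le j$. This remains true if $W$ ranges only over the minimal pair cuts
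of size at most $\ell$.
\end{lemma}
\begin{proof}
Clearly $\Opt[u,j]\le\Del[u,j]$. Let $W$ be a pair cut, and for each $z\in W$ take a
multicut of $T_z$ that contains $z$. Every terminal path of $T_u$ has an end in some
$T_z$ with $z\in W$, so it lies in $T_z$ or passes through $z$. The union of the chosen
sets is therefore a multicut of $T_u$. Hence $\Opt[u,j]$ is at most each of the sums.

Conversely, let $S$ attain $\Opt[u,j]$. If $u\in S$, then $\Opt[u,j]=\Del[u,j]$.
Otherwise $S$ is a pair cut of $D_u$, because the component of $u$ in $T_u-S$ contains
no terminal pair. Let $W\subseteq S$ be a minimal pair cut. No vertex of $W$ is an
ancestor of another. So the trees $T_z$ with $z\in W$ are disjoint, and each contains a
leaf of $T$, which gives $|W|\le\ell$. Each $S\cap V(T_z)$ is a multicut of $T_z$ that
contains $z$. With $j_z=|S\cap V(T_z)|$ we get $\sum_{z\in W}\Del[z,j_z]\le\wt(S)$.
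\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:leaves}]
We fill both tables from the leaves upwards. We have
\[
\Del[u,j]=\wt(u)+\min\sum_c\Opt[c,j_c],
\]
where $c$ ranges over the children of $u$ and the minimum is over all $j_c\ge0$ with
$\sum_cj_c\le j-1$. This is a $(\min,+)$-convolution and takes polynomial time.

To compute $\Opt[u,j]$, apply Corollary~\ref{cor:layout} to $D_u$ with bound $\ell$. In
each layout, replace every value $z$ by consecutive values $(z,1),\dots,(z,k)$. The
value $(z,i)$ has size $i$ and weight $\Del[z,i]$, and it is omitted if this weight is
infinite. The formula remains a threshold formula, and we solve it with
Lemma~\ref{lem:csp} for $K=j$. Every satisfying assignment selects a pair cut, and every
minimal pair cut of size at most $\ell$ is selected in some layout. By
Lemma~\ref{lem:tree}, $\Opt[u,j]$ is the minimum of $\Del[u,j]$ and the weights found.

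There are $\OO(n^2)$ entries, and by~\eqref{eq:log} each takes time
$2^{\OO(\ell\log\ell)}\cdot n^{\OO(1)}$. The answer is yes if and only if
$\Opt[u,k]\le\ww$ for the root $u$.
\end{proof}

\section{Future Directions}\label{sec:future}

\textsc{Vertex Cover} is the special case of \wmct in which the tree is a star with a
protected centre. Under the Exponential Time Hypothesis there is therefore no algorithm
with running time $2^{o(k)}\cdot n^{\OO(1)}$ or $2^{o(\ell)}\cdot n^{\OO(1)}$
(see~\cite{Book}). We have neither reached these bounds nor ruled out reaching them.
The main open question is whether \wmct can be solved in time
$2^{\OO(k)}\cdot n^{\OO(1)}$. On trees, the logarithmic factor enters in two places:
each augmentation step has polynomially many options, and the degree in
Lemma~\ref{lem:merge} is linear in the number of variables. On general graphs we know of
no single-exponential algorithm even without weights.

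The theorem of Kim et al.~\cite{FA1} also covers star cuts and returns a witnessing
flow, and this stronger form is used for Boolean constraint satisfaction in~\cite{FA3}.
It would be interesting to know whether probes give the bound $2^{\OO(k\log k)}$ there
as well.

\end{document}
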